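\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{\bf A spectral gap inequality for rational homology three-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an inequality between the Hodge spectrum, the volume $V$, and the first homology group $H$ of a rational homology three-sphere. The manifold either has bounded geometry or is hyperbolic, in the latter case with no condition on the injectivity radius. Let $\lambda$ and $\mu$ be the spectral gaps on functions and on coexact $1$-forms, cut off at $1$. We show that $\lambda^{3/2}\mu V$ is bounded by $1+\log|H|$, up to a constant and a power of $\log V$. The Hodge Laplacian of an integer homology sphere therefore has a positive eigenvalue below $V^{-2/5+o(1)}$, and a gap of order $V^{-\sigma}$ with $\sigma<2/5$ forces torsion of stretched exponential size. The proof places many random copies of the complete graph $K_6$ in the manifold. The two gaps make their linking numbers small. By the Conway--Gordon theorem, each copy must then carry homology of its own.
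\end{abstract}

\section{Introduction}

A large closed surface can have a large spectral gap only if its topology is complicated. The inequality of Yang and Yau \cite{YY} makes this precise: on an orientable surface of genus $g$, the product of the first positive eigenvalue and the area is at most $8\pi(1+g)$. We present a counterpart in dimension three. It involves two eigenvalues, and the logarithm of the order of the first homology group takes the place of the genus.

Let $M$ be a closed, connected, oriented Riemannian three-manifold of volume $V$. We assume that $M$ is a rational homology sphere, which means that $H:=H_1(M;\Z)$ is finite. We write $\lambda_1$ for the first positive eigenvalue of the Laplacian on functions, and $0<\lambda_1^*\le\lambda_2^*\le\dots$ for the eigenvalues of the Maxwell problem
\begin{equation}
 d^*d\,a=\lambda^* a,\qquad d^*a=0
\end{equation}
for $1$-forms $a$. The smallest positive eigenvalue of the Hodge Laplacian, taken over all degrees, is
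\begin{equation}
 \Lambda:=\min\{\lambda_1,\lambda_1^*\}.
\end{equation}
Manifolds with controlled local geometry, large $V$, and $\Lambda$ bounded below are three-dimensional spectral expanders. We ask how close an integer homology sphere can come to being such an expander, and how much torsion a given pair of gaps requires. The answer is a power law in the volume.

\subsection{Literature}

The coexact spectrum of hyperbolic three-manifolds enters the study of torsion growth through the Cheeger--M\"uller theorem \cite{BSV}, and it enters Floer theory through the Seiberg--Witten equations \cite{LL}. The eigenvalue $\lambda_1^*$ has been compared with filling areas of loops in \cite{LS,BC,Rudd}. The constants in these comparisons deteriorate with the volume or the diameter. Rudd \cite{Rudd} also gave examples in which $\lambda_1^*$ is exponentially small in $V$.

In the opposite direction, Abdurrahman, Adve, Giri, Lowe, and Zung \cite{AAGLZ} constructed infinitely many hyperbolic integer homology spheres with $\lambda_1^*$ bounded below. Further families of rational homology spheres with this property appear in \cite{LL26}. A coexact gap alone thus does not force torsion. It is shown in \cite{AAGLZ} that a uniform coexact gap does force exponential torsion growth when the rank of the fundamental group is bounded. The same paper raises the question of hyperbolic spectral expanders.

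Zung \cite{Zung} constructed three-manifolds that are expanders in all dimensions, without requiring hyperbolicity. He also proved that expansion, in the sense of filling inequalities for rational cycles, forces large torsion. Filling constants and torsion growth are studied further in \cite{Rudd26}.

The torsion theorems of \cite{AAGLZ} and \cite{Zung} are the results closest to ours. We assume neither a bound on the rank nor a filling inequality. The gaps may decay like powers of the volume, and a hyperbolic manifold may contain arbitrarily short geodesics. We are not aware of a published upper bound for $\Lambda$ on integer homology spheres by a negative power of $V$.

Several known ideas enter the proof. Biswal, Lee, and Rao \cite{BLR} bounded eigenvalues of graphs on surfaces by routing a complete graph with small $\ell^2$-congestion and counting crossings. We follow this scheme, with crossings replaced by the intrinsic linking of $K_6$, due to Conway and Gordon \cite{CG} and Sachs \cite{Sachs}. The routing comes from Bourgain's embedding theorem and duality, as in \cite{LLR}. We express line integrals as volume integrals against divergence-free fields, a form of Poincar\'e duality that is also used for Maxwell's equations in \cite{BBF} and \cite[Section 2.3]{LaS}.

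\subsection{Geometry}\label{ssec.geometry}

We treat two classes of manifolds. An exponent $\theta$ records the only difference in the results.
\begin{itemize}
\item[(B)] The sectional curvatures lie in $[-1,1]$ and the injectivity radius is at least $r_0\in(0,1]$. We set $\theta:=1$.
\item[(H)] The manifold is hyperbolic. We set $\theta:=3/2$.
\end{itemize}

\paragraph{The thick part.}
In case (B) we set $M':=M$. In case (H) we use the thick-thin decomposition for a fixed Margulis constant, see \cite[Chapter D]{BP}. The thin part is a disjoint union of open round tubes about closed geodesics. Their radii $R_i$ tend to infinity as the lengths of the cores tend to zero. We call a tube \emph{deep} if $R_i\ge4$. We obtain $M'$ by deleting from each deep tube the concentric open tube of radius $R_i-1$.

The set $M'$ is compact and connected. Within distance $1$ of $M'$, the injectivity radius is bounded below by a universal number $r_0\in(0,1]$. Indeed, a tube that is not deep has a core of definite length. In a deep tube, if $d$ is the displacement of a power of the core isometry, then $\sinh(d/2)$ changes by a bounded factor between the radii $R_i-2$ and $R_i$.

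\paragraph{The network of wires.}
Let $s:=r_0/10$, let $X$ be a maximal $s$-separated subset of $M'$, and let $N:=|X|$. We join two distinct points of $X$ by the minimizing geodesic if their distance is at most $4s$, and we orient these edges arbitrarily. This defines a graph $(X,E)$. It is connected, since the balls $B(x,s)$ cover $M'$. Each ball $B_x:=B(x,6s)$, $x\in X$, is embedded and has uniformly bi-Lipschitz normal coordinates. By volume comparison, it meets a bounded number of the other balls $B_y$. In particular, the degree of the graph is bounded.

Two walks in the graph are \emph{close} if $B_x\cap B_y\neq\emptyset$ for some vertex $x$ of the first walk and some vertex $y$ of the second.

\subsection{Main result}

Only small eigenvalues matter here, so we cut off at $1$ and abbreviate
\[
 \lambda:=\min\{1,\lambda_1\},\qquad
 \mu_j:=\min\{1,\lambda_j^*\},\qquad
 L:=\log(2+V).
\]

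\begin{theorem}\label{thm.main}
Let $M$ be a rational homology three-sphere that satisfies {\rm(B)} or {\rm(H)}. Then
\begin{align}
 \lambda^{3/2}\,\mu_1\,V&\le C\,L^{3\theta}\,(1+\log|H|),\label{eq.main1}\\
 \lambda^{2}\,V^2&\le C\,L^{4\theta}\,(1+\log|H|)\sum_{j=1}^{\lceil V\rceil}\frac1{\mu_j}.\label{eq.main2}
\end{align}
The constant $C$ depends only on $r_0$ in case {\rm(B)} and is universal in case {\rm(H)}.
\end{theorem}

\medskip\noindent\emph{1. Integer homology spheres.}
For $H=0$, inequality \eqref{eq.main1} gives
\begin{equation}\label{eq.decay}
 \min\{1,\Lambda\}\le C\,V^{-2/5}L^{6\theta/5}.
\end{equation}
This holds for every closed hyperbolic integer homology sphere, and for every metric of bounded geometry on $S^3$. If $\lambda_1$ stays bounded below along a sequence of such manifolds with $V\to\infty$, then $\lambda_1^*\le V^{-1+o(1)}$.

\smallskip\noindent\emph{2. Torsion growth.}
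If $V\ge1$ and $\Lambda\ge V^{-\sigma}$ with $0\le\sigma<2/5$, then
\begin{equation}
 1+\log|H|\ge C^{-1}\,V^{1-5\sigma/2}L^{-3\theta}.
\end{equation}
In case (B), a cover by convex balls yields a presentation of $H$ with $O(V)$ generators and relations of bounded length. Hadamard's inequality then gives $\log|H|\le CV$. In this case, a gap $\Lambda\ge V^{-o(1)}$ therefore determines the growth exponent of the torsion: $\log|H|=V^{1-o(1)}$.

\smallskip\noindent\emph{3. Comments on the second inequality.}
Estimate \eqref{eq.main2} is less sensitive to a few exceptional eigenvalues than \eqref{eq.main1}. For an integer homology sphere with $\lambda_1$ bounded below, the sum in \eqref{eq.main2} is at least $V^{2-o(1)}$. Hence $\lambda_1^*$ can be as large as $V^{-1-o(1)}$ only if $V^{1-o(1)}$ coexact eigenvalues lie below $V^{-1+o(1)}$.

\smallskip\noindent\emph{4. Comments on the exponents.}
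We do not claim that the exponent $2/5$ or the logarithmic factors are optimal. Large round spheres have $\Lambda\asymp V^{-2/3}$. In case (B), the best exponent in \eqref{eq.decay} thus lies between $2/5$ and $2/3$.

\medskip\noindent{\bf Interpretation of the result.}
Think of a loop as a wire that carries a unit current. Its linking number with a second loop is the circulation of its magnetic field along that loop. A coexact gap bounds the energy of the field. A gap on functions lets us spread the second loop over the manifold, so that it rarely meets a strong field. Random loops then have very small linking numbers. In an integer homology sphere these numbers must vanish, but some linking is unavoidable in every copy of $K_6$. In a rational homology sphere, each copy can escape this conflict only by using up a share of the group $H$.

\medskip\noindent{\bf Notation.}
The letters $c$ and $C$ stand for positive numbers that depend at most on $r_0$. A walk in the graph is identified with its oriented $1$-chain in $\Z^E\subset\R^E$. The Euclidean norm is $|\cdot|$; operator and Hilbert--Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_{\rm HS}$. For an edge $e$ from $x$ to $y$ we set $\delta f(e):=f(y)-f(x)$. Since the theorem is trivial for bounded $V$, we assume that $V$ is large.

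\section{Currents and linking numbers}

This section contains the deterministic part of the proof. We translate the two spectral gaps into statements about the network, and then extend the Conway--Gordon obstruction to rational homology spheres.

\paragraph{The linking form.}
Let $u$ and $v$ be disjoint integral $1$-cycles in $M$. There are an integer $n\ge1$ and an integral $2$-chain $\Sigma$ with $\partial\Sigma=nu$. The linking number is $\lk(u,v):=(\Sigma\cdot v)/n\in\Q$. Its reduction modulo $\Z$ depends only on the homology classes. It defines the symmetric bilinear linking form
\[
 \ell:H\times H\to\Q/\Z,\qquad \ell([u],[v])=\lk(u,v)\bmod\Z .
\]

\subsection{The two gaps on the network}

\begin{lemma}[Poincar\'e inequality]\label{lem.poincare}
We have $cV\le N\le CV$ and $|E|\le CV$. Every $f:X\to\R$ with mean value $\bar f$ satisfies
\begin{equation}\label{eq.poincare}
 \sum_{x\in X}|f(x)-\bar f|^2\le\frac{C\,L^{2\theta-2}}{\lambda}\,|\delta f|^2 .
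\end{equation}
\end{lemma}

In case (B) this is a standard discretization estimate, cf.\ \cite{Kanai}. The logarithmic loss in case (H) is the one found by Hamenst\"adt \cite{Ham} for the Neumann eigenvalues of the thick part. Appendix \ref{app} contains a proof of the version stated here.

\paragraph{The currents $J_e$.}
For $x\in X$, let $\rho_x$ be a smooth $3$-form with integral $1$ and compact support in $B(x,s)$, given by a fixed bump function in normal coordinates. For an edge $e$ from $x$ to $y$, we choose a smooth $2$-form $J_e$ with compact support in $B_x$ such that
\begin{equation}
 dJ_e=\rho_x-\rho_y,\qquad \|J_e\|_{L^2}\le C .
\end{equation}
Such a form is provided by Bogovski\u\i's solution of the divergence equation in a ball \cite[Section III.3]{Galdi}, applied in normal coordinates about $x$. For $u\in\R^E$ we set $J_u:=\sum_eu_eJ_e$ and $Su:=*J_u$. The supports have bounded overlap, so $S$ maps $\R^E$ to the square integrable $1$-forms with $\|S\|\le C$.

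There are no harmonic $1$-forms on $M$. Let $K$ be the inverse of $*d$ on coexact $1$-forms, extended by zero on exact forms. This operator is compact and self-adjoint, with singular values $(\lambda_j^*)^{-1/2}$. We define the symmetric $E\times E$ matrix
\[
 q:=S^*KS,\qquad q(u,v):=u\cdot qv .
\]

\begin{lemma}[The linking matrix]\label{lem.q}
The matrix $q$ satisfies
\begin{equation}\label{eq.qnorms}
 \|q\|^2\le\frac C{\mu_1},\qquad
 \|q\|_{\rm HS}^2\le C\sum_{j=1}^{\lceil V\rceil}\frac1{\mu_j}.
\end{equation}
If $u$ and $v$ are closed walks that are not close, then $q(u,v)=\lk(u,v)$.
\end{lemma}

\begin{proof}
The $j$-th singular value of $q$ is at most $\|S\|^2\mu_j^{-1/2}$, and there are $|E|\le CV$ singular values. Since $1/\mu_j$ is non-increasing, we obtain \eqref{eq.qnorms}.

For a closed walk $u$, let $U_u$ be the union of the balls $B_x$ over its vertices. We claim that every smooth closed $1$-form $b$ on $U_u$ satisfies
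\begin{equation}\label{eq.circ}
 \int_M b\wedge J_u=\int_u b .
\end{equation}
For a vertex $x$ of $u$ and a primitive $f$ of $b$ on $B(x,s)$, the number $c_x:=\int f\rho_x-f(x)$ does not depend on the primitive. For an edge $e$ of $u$, oriented from $x$ to $y$, we take a primitive $f$ on $B_x$ and integrate by parts:
\[
 \int_M b\wedge J_e=\int_M f\,(\rho_y-\rho_x)=\int_e b+c_y-c_x .
\]
The numbers $c_x$ cancel along a closed walk, which proves \eqref{eq.circ}. In other words, the closed form $J_u$ represents the Poincar\'e dual of $u$ in $H^2_c(U_u;\R)$.

Now let $U_u\cap U_v=\emptyset$. The form $*J_v$ is coclosed, hence coexact, and $a:=KSv$ solves $da=J_v$. In particular, $a$ is closed on $U_u$. For a smooth chain $\Sigma$ with $\partial\Sigma=nu$, identity \eqref{eq.circ} and Stokes' theorem give
\[
 q(u,v)=\int_M a\wedge J_u=\int_u a=\frac1n\int_\Sigma J_v=\frac{\Sigma\cdot v}{n}.
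\]
The last step uses that $J_v$ is dual to $v$ in $U_v$ and that $\partial\Sigma$ lies outside $U_v$.
\end{proof}

\subsection{Intrinsic linking in a rational homology sphere}

The graph $K_6$ has ten unordered pairs $\{T,T^c\}$ of disjoint triangles. The theorem of Conway and Gordon \cite{CG} states that, for every tame embedding of $K_6$ in $S^3$,
\begin{equation}\label{eq.CG}
 \sum_{\{T,T^c\}}\lk_{S^3}(T,T^c)\equiv1\pmod 2 .
\end{equation}
In $M$ the linking numbers are rational and may all be small. The next lemma shows that the linking form must then be far from trivial on the graph.

\begin{lemma}\label{lem.K6}
Let $g:K_6\to M$ be a continuous map under which disjoint edges have disjoint images. Assume that $|\lk(gT,gT^c)|<1/10$ for all ten pairs. Then there are oriented triangles $T$ and $T'$, not necessarily disjoint or distinct, with
\begin{equation}\label{eq.defect}
 \dist\bigl(\ell([gT],[gT']),\Z\bigr)\ge\frac1{10}.
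\end{equation}
\end{lemma}

\begin{proof}
By the Lickorish--Wallace theorem \cite{Lick}, $M$ arises from integral surgery on a link in $S^3$. Its symmetric linking matrix $A$ presents $H$ and is therefore invertible over $\Q$. After a small homotopy, $g$ is a tame embedding that misses the cores of the surgery tori. After an isotopy, it misses these tori altogether. Neither step changes the quantities in the lemma. We may thus regard $K_6$ as a graph in the link exterior, and we drop $g$ from the notation.

For a cycle $u$ in the exterior, let $n(u)$ be the vector of its linking numbers in $S^3$ with the components of the surgery link. We set $B(u,v):=n(u)\cdot A^{-1}n(v)$. The surgery formula for linking numbers, see e.g.\ \cite{Hoste}, states that
\begin{equation}\label{eq.surgery}
 \lk(u,v)=\lk_{S^3}(u,v)-B(u,v)
\end{equation}
for disjoint cycles. Pushing one cycle off the other, we find $\ell([u],[v])=-B(u,v)\bmod\Z$ for all cycles.

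Suppose that \eqref{eq.defect} fails for all $T$ and $T'$. The ten triangles through a fixed vertex form a basis of the cycle lattice of $K_6$. Rounding the values of $B$ on this basis defines a symmetric integer form $B_0$, with rounding errors below $1/10$. Every triangle is a signed sum of at most three basis elements, so $|B-B_0|<9/10$ on pairs of triangles. By \eqref{eq.surgery}, the integer $\lk_{S^3}(T,T^c)-B_0(T,T^c)$ has absolute value less than $1$. It vanishes, and \eqref{eq.CG} shows that $\sum B_0(T,T^c)$ is odd.

On the other hand, the cycle lattice is a direct summand of the lattice of $1$-chains. Hence $B_0$ extends to a symmetric integer form on $1$-chains. Two disjoint edges $e$ and $f$ lie in opposite triangles for exactly two of the ten pairs, because the two remaining vertices can be distributed in two ways. Modulo $2$ the orientations play no role, and we obtain
\[
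 \sum_{\{T,T^c\}}B_0(T,T^c)\equiv2\sum_{\{e,f\}\ \rm disjoint}B_0(e,f)\equiv0\pmod2 .
\]
This contradiction proves the lemma.
\end{proof}

\section{The torsion estimate}

We now construct many maps to which Lemma \ref{lem.K6} applies. The first step is to find random paths that are both short and well spread. The second step is to show that the homology classes of different copies of $K_6$ are essentially independent.

\subsection{Random paths with small overlap}

A \emph{routing} assigns to every ordered pair $(x,y)\in X^2$ a probability measure on the simple paths from $x$ to $y$. For $x=y$ the path is constant. Choosing $x$ and $y$ independently and uniformly, we obtain a random path $p$. We write $\one_p\in\{0,1\}^E$ for the indicator of its set of edges.

\begin{lemma}\label{lem.routing}
For a sufficiently large constant $C_0$, the number
\begin{equation}\label{eq.kappa}
 \kappa:=\frac{C_0\,L^{2\theta}}{\lambda V}
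\end{equation}
is at least $1/N$, and there is a routing with
\begin{equation}\label{eq.routing}
 \Ex\,(\one_p\cdot f)^2\le\kappa\,|f|^2\qquad\text{for all }f\in\R^E .
\end{equation}
\end{lemma}

\begin{proof}
The first assertion follows from $N\ge cV$. Let $W$ be a positive semidefinite $E\times E$ matrix of trace $1$, and set $w_e:=\sqrt{W_{ee}}$. Since $|W_{ef}|\le w_ew_f$, every path satisfies $\one_p\cdot W\one_p\le(\one_p\cdot w)^2$.

Let $d_w$ be the shortest-path pseudometric on $X$ with edge lengths $w_e$. Bourgain's theorem \cite{Bourgain} provides a map $\Phi$ from $X$ to a Euclidean space with
\[
 d_w(x,y)\le|\Phi(x)-\Phi(y)|\le C\log(2+N)\,d_w(x,y).
\]
We route along shortest paths for $d_w$ and apply \eqref{eq.poincare} to each component of $\Phi$. This gives
\[
 \Ex\,(\one_p\cdot W\one_p)
 \le\frac1{N^2}\sum_{x,y}d_w(x,y)^2
 \le\frac2N\sum_x|\Phi(x)-\bar\Phi|^2
 \le\frac{C\,L^{2\theta}}{\lambda N}\sum_ew_e^2\le\kappa .
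\]
The routings and the matrices $W$ form compact convex sets, and the left hand side is affine in each of them. By the minimax theorem, a single routing satisfies the bound for all $W$. Matrices of rank one yield \eqref{eq.routing}.
\end{proof}

We fix this routing from now on.

\begin{proposition}\label{prop.overlap}
Two independent copies $p$ and $p'$ of the random path satisfy
\begin{align}
 \Pb(p\text{ and }p'\text{ are close})&\le C\kappa,\label{eq.close}\\
 \Ex\,q(p,p')^2&\le\min\bigl\{\kappa^{3/2}|E|^{1/2}\|q\|^2,\ \kappa^2\|q\|_{\rm HS}^2\bigr\}.\label{eq.second}
\end{align}
\end{proposition}

\begin{proof}
The vector $b:=\Ex\,\one_p$ satisfies $|b|^4\le\Ex(\one_p\cdot b)^2\le\kappa|b|^2$, hence $|b|^2\le\kappa$. The probability $\pi_x$ that $p$ visits $x$ is at most $1/N+\sum_{e\ni x}b_e$. The degree is bounded, so $\sum_x\pi_x^2\le C\kappa$. By independence, the probability in \eqref{eq.close} is at most the sum of $\pi_x\pi_y$ over all pairs with $B_x\cap B_y\ne\emptyset$. Bounded overlap of the balls gives \eqref{eq.close}.

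Let $\Gamma:=\Ex\,(p\otimes p)$ be the second moment matrix of the oriented chain $p$. Applying \eqref{eq.routing} to the vector with entries $|f_e|$, we find $0\le\Gamma\le\kappa\,{\rm id}$. The choice $f\equiv1$ bounds the expected length of the path,
\[
 \tr\Gamma=\Ex\sum_e\one_p(e)\le(\kappa|E|)^{1/2}.
\]
It follows that $\|\Gamma\|_{\rm HS}^2\le\kappa\tr\Gamma\le\kappa^{3/2}|E|^{1/2}$. Independence and the Cauchy--Schwarz inequality give
\[
 \Ex\,q(p,p')^2=\tr(q\Gamma q\Gamma)\le\|q\Gamma\|_{\rm HS}^2 .
\]
The right hand side is bounded by both $\|q\|^2\|\Gamma\|_{\rm HS}^2$ and $\|\Gamma\|^2\|q\|_{\rm HS}^2$. This proves \eqref{eq.second}.
\end{proof}

\subsection{Counting homology classes}

One copy of $K_6$ with small linking numbers shows only that $H\neq0$. We use the linking form to tell the classes of different copies apart. The number of copies that can be accommodated is inversely proportional to
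\begin{equation}
 \eps:=\kappa+\Ex\,q(p,p')^2 .
\end{equation}

\begin{proposition}\label{prop.count}
There holds $\eps\,(1+\log|H|)\ge c$.
\end{proposition}

\paragraph{Construction of the frames.}
A \emph{frame} consists of six independent uniform points of $X$ and fifteen paths that connect them in pairs. Given the points, the paths are drawn independently from the routing. A frame defines a continuous map $K_6\to M$, and each of its paths has the law of $p$.

We draw $m\ge1$ independent frames. Two of the $15m$ paths are \emph{unrelated} if they belong to different frames, or to disjoint edges of $K_6$ in the same frame. Unrelated paths are independent. A frame is \emph{good} if the following two conditions hold.
\begin{itemize}
\item[(i)] None of its paths is close to an unrelated path.
\item[(ii)] The sum of $q(p,p')^2$, over all paths $p$ of the frame and all paths $p'$ unrelated to $p$, is at most $10^{-4}$.
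\end{itemize}
These conditions involve at most $225m$ pairs. By \eqref{eq.close} and Markov's inequality, a given frame fails to be good with probability at most $C_1m\eps$. If
\begin{equation}\label{eq.m}
 C_1m\eps\le\tfrac12,
\end{equation}
then some outcome has $k\ge m/2$ good frames. We fix such an outcome and number its good frames from $1$ to $k$.

\paragraph{Properties of good frames.}
By (i), disjoint edges of a good frame have disjoint images. By Lemma \ref{lem.q}, the linking number of two disjoint triangles is a signed sum of nine numbers $q(p,p')$ that occur in (ii). Its absolute value is therefore at most $3/100$. Lemma \ref{lem.K6} provides triangles $u_i$ and $v_i$ in the $i$-th good frame such that
\begin{equation}\label{eq.diag}
 \ell_i:=\ell([u_i],[v_i])\quad\text{satisfies}\quad\dist(\ell_i,\Z)\ge\frac1{10}.
\end{equation}
For $j\ne i$ we set $a_{ji}:=q(u_j,v_i)$. Lemma \ref{lem.q}, conditions (i) and (ii), and the Cauchy--Schwarz inequality give
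\begin{equation}\label{eq.off}
 \ell([u_j],[v_i])=a_{ji}\bmod\Z,\qquad\sum_{j\ne i}a_{ji}^2\le9\cdot10^{-4}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop.count}]
Let $m$ satisfy \eqref{eq.m}, and let the frames be fixed as above. With independent uniform bits $\xi_1,\dots,\xi_k\in\{0,1\}$ we form the random class
\[
 Y:=\sum_{j=1}^k\xi_j[u_j]\in H .
\]
We show that most bits can be recovered from $Y$. Bilinearity of $\ell$ and \eqref{eq.off} yield
\begin{equation}\label{eq.decode}
 \ell(Y,[v_i])-\frac12\sum_{j\ne i}a_{ji}=\xi_i\ell_i+\zeta_i\quad\text{in }\R/\Z,
 \qquad\zeta_i:=\sum_{j\ne i}\Bigl(\xi_j-\frac12\Bigr)a_{ji}.
\end{equation}
The variable $\zeta_i$ has mean zero and variance at most $\frac94\cdot10^{-4}$. Chebyshev's inequality gives $\Pb(|\zeta_i|\ge1/20)\le9/100$.

We set $\hat\xi_i:=0$ if the left hand side of \eqref{eq.decode} has distance less than $1/20$ from $\Z$, and $\hat\xi_i:=1$ otherwise. Then $\hat\xi_i$ is a function of $Y$. By \eqref{eq.diag}, it equals $\xi_i$ whenever $|\zeta_i|<1/20$.

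We conclude with Fano's argument, writing $\Ent$ for Shannon entropy. Given $Y$, the bit $\xi_i$ is determined by the indicator of the event $\hat\xi_i\ne\xi_i$, which has probability below $1/10$. Hence
\[
 \Ent(\xi_i\mid Y)\le\tfrac1{10}\log10+\tfrac9{10}\log\tfrac{10}9<\tfrac13 .
\]
Subadditivity of entropy gives
\[
 k\log2=\Ent(\xi)\le\Ent(Y)+\sum_{i=1}^k\Ent(\xi_i\mid Y)\le\log|H|+\frac k3 .
\]
Since $\log2>2/3$, we obtain $\log|H|\ge k/3\ge m/6$.

The inequality $\log|H|\ge m/6$ also holds for $m=0$. We may therefore take $m=\lfloor1/(2C_1\eps)\rfloor$, which yields $1/(2C_1\eps)\le1+6\log|H|$.
\end{proof}

\subsection{Derivation of the spectral inequalities}

It remains to insert the two bounds of \eqref{eq.second} into Proposition \ref{prop.count}. In both cases we use $\kappa V\ge c$ and $\mu_j\le1$ to absorb the first term of $\eps$.

\paragraph{Proof of \eqref{eq.main1}.}
The first bounds in \eqref{eq.second} and \eqref{eq.qnorms}, together with \eqref{eq.kappa}, give
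\[
 \eps\le\kappa+\frac{C\kappa^{3/2}V^{1/2}}{\mu_1}
 \le\frac{C\kappa^{3/2}V^{1/2}}{\mu_1}
 \le\frac{C\,L^{3\theta}}{\lambda^{3/2}\mu_1V}.
\]
Proposition \ref{prop.count} turns this into \eqref{eq.main1}.

\paragraph{Proof of \eqref{eq.main2}.}
The second bounds in \eqref{eq.second} and \eqref{eq.qnorms} give
\[
 \eps\le\kappa+C\kappa^2\sum_{j=1}^{\lceil V\rceil}\frac1{\mu_j}
 \le\frac{C\,L^{4\theta}}{\lambda^2V^2}\sum_{j=1}^{\lceil V\rceil}\frac1{\mu_j},
\]
since the sum is at least $V$. Proposition \ref{prop.count} yields \eqref{eq.main2}, and Theorem \ref{thm.main} is proved. \qed

\section*{Conclusions}

For hyperbolic rational homology three-spheres, and for those of bounded geometry, the two spectral gaps and the volume bound the logarithm of the torsion from below. The dependence on both gaps is polynomial. Integer homology spheres therefore miss spectral expansion by a power of the volume, although the coexact gap by itself can stay open \cite{AAGLZ}.

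The power $3/2$ of $\lambda$ has two sources. One factor $\lambda$ measures how well paths can be spread. The remaining factor $\lambda^{1/2}$ comes from their length. We do not know whether the latter can be removed. If it can, the exponent $2/5$ in \eqref{eq.decay} improves to $1/2$.

\appendix
\section{The Poincar\'e inequality on the network}\label{app}

We prove Lemma \ref{lem.poincare}. The balls $B(x,s/2)$ are disjoint and have volume at least $c$, so $N\le CV$ and $|E|\le CV$.

\paragraph{Interpolation.}
Let $\psi_x:=(2s-\dist(\cdot,x))_+$. On the $s/2$-neighborhood of $M'$ we have $\sum_x\psi_x\ge s/2$, and we define there
\[
 F:=\sum_xf(x)\psi_x\Big/\sum_x\psi_x .
\]
The vertices within distance $2s$ of a point $z$ are pairwise adjacent, and their number is bounded. Consequently,
\begin{align}
 |\nabla F(z)|^2&\le C\sum_{e\ {\rm near}\ z}|\delta f(e)|^2&&\text{almost everywhere},\label{eq.grad}\\
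 |F(z)-f(x)|^2&\le\sum_{e\ni x}|\delta f(e)|^2&&\text{for }z\in B(x,s/4).\label{eq.value}
\end{align}
Here an edge is near $z$ if both of its endpoints are within distance $2s$ of $z$.

It suffices to show $V\le CN$ and to find $\tilde F\in H^1(M)$ that agrees with $F$ on all balls $B(x,s/4)$ and satisfies
\begin{equation}\label{eq.ext}
 \int_M|\nabla\tilde F|^2\le C\,L^{2\theta-2}|\delta f|^2 .
\end{equation}
Indeed, let $t$ be the mean of $\tilde F$. Then \eqref{eq.value} and the definition of $\lambda_1$ give
\[
 \sum_x|f(x)-\bar f|^2\le\sum_x|f(x)-t|^2
 \le C\int_M|\tilde F-t|^2+C|\delta f|^2
 \le\frac{C\,L^{2\theta-2}}\lambda|\delta f|^2 .
\]
In case (B), the balls $B(x,s)$ cover $M$, and we can take $\tilde F=F$.

\paragraph{Geometry of the tubes.}
In case (H) we consider, in each deep tube, the concentric tube $W$ of radius $R:=R_i-1-s/4\ge2$. Its interior misses the balls $B(x,s/4)$. The function $F$ is defined outside these interiors, and in particular on the flat torus $Z:=\partial W$. In Fermi coordinates, the metric of $W$ is
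\[
 dr^2+\sinh^2r\,d\varphi^2+\cosh^2r\,dz^2 .
\]
The outer collars of width $s$ of the tori $Z$ are embedded and disjoint, and the area element increases outwards. Comparing with the volume of $B(x,3s)$, we see that the tori have total area at most $C$ in each ball $B(x,2s)$. These balls cover the complement of the interiors of the tubes $W$. Together with \eqref{eq.grad}, this gives
\begin{equation}\label{eq.trace}
 \sum_Z{\rm area}(Z)\le CN,\qquad\sum_Z\int_Z|\nabla_ZF|^2\le C|\delta f|^2 ,
\end{equation}
where we use that the argument for \eqref{eq.grad} bounds the local Lipschitz constant of $F$ at every point. Since ${\rm vol}(W)=\frac12\tanh R\cdot{\rm area}(Z)$, we obtain $V\le CN$.

An essential loop on $Z$ is either essential in $M$ or a non-zero multiple of the meridian. In both cases its length is at least $c$. Hence ${\rm diam}(Z)\le C\,{\rm area}(Z)\le CV$. For $g:=F|_Z$ with mean $\bar g$, the Poincar\'e inequality of a flat torus gives
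\begin{equation}\label{eq.torus}
 \int_Z|g-\bar g|^2\le CV^2D,\qquad D:=\int_Z|\nabla_Zg|^2 .
\end{equation}

\paragraph{Extension into a tube.}
We regard $g$ as a function of $(\varphi,z)$ on each torus $Z_r$ of radius $r$. Its tangential energy is
\begin{equation}\label{eq.tang}
 \int\bigl(g_\varphi^2\coth r+g_z^2\tanh r\bigr)\,d\varphi\,dz\le CD\qquad\text{for }1\le r\le R .
\end{equation}
We set $r_1:=\max\{1,R-1-L\}$. Let $\chi(r)$ vanish for $r\le r_1$, equal $1$ for $r\ge r_1+1$, and be linear in between. If $r_1>1$, we put $g_0:=\bar g$. If $r_1=1$, we let $g_0(z)$ be the average of $g$ over $\varphi$. In both cases,
\begin{equation}\label{eq.cut}
 \int_{Z_r}|g-g_0|^2\le CD\qquad\text{for }r_1\le r\le r_1+1 .
\end{equation}
In the first case this follows from \eqref{eq.torus}, because the area element of $Z_r$ is at most $Ce^{-2L}\le CV^{-2}$ times that of $Z$. In the second case it is the Poincar\'e inequality on the circles $\{z={\rm const}\}$.

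We define $\tilde F:=g_0+\chi\,(g-g_0)$ in $W$, and $\tilde F:=F$ outside the tubes. By \eqref{eq.cut}, the radial derivative contributes at most $CD$ to the energy in $W$. By \eqref{eq.tang}, which also holds for $g_0$, the tangential derivatives contribute at most $C(R-r_1)D\le CLD$ in $\{r\ge r_1\}$. In $\{r\le r_1\}$ we have $\tilde F=g_0$. Its energy there is zero in the first case and at most $CD$ in the second. Summing over the tubes and using \eqref{eq.grad} and \eqref{eq.trace}, we obtain \eqref{eq.ext} with $2\theta-2=1$. \qed

\end{document}
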